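# Linnik's problem for invariant polynomials without maximality or non-focusing assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskin and Oh proved that the integer points on the level sets $f=m$ of an invariant polynomial equidistribute when the stabilizer is semisimple without compact factors, provided that it is maximal or that the points do not "focus". We show that focusing is ruled out by the geometry of the hypersurface $f=0$. Suppose that this hypersurface has rational singularities, and that it has a dense orbit or the stabilizer has finite centralizer. Then the asymptotic formula holds for every $m$, with a power saving. Without a rate, it also holds for stabilizers with compact factors. We deduce the Hardy–Littlewood formula for Freudenthal's quartic forms, including the $E_7$ quartic. An example shows that the hypothesis on singularities cannot be dropped.

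## 1. Introduction

### 1.1. Previous results

Let $f$ be an integral form of degree $d$ whose level set $f=1$ is a homogeneous space $H\backslash G$, with $G$ and $H$ semisimple. Linnik's problem asks for the number of integer solutions of $f(x)=m$ with $m^{-1/d}x$ in a fixed compact set.

- Eskin and Oh [EO] obtained an asymptotic formula, without a rate, when $H(\mathbb R)$ has no compact factors and $H$ is maximal. For non-maximal $H$ they assume that the solutions are not *focused*, which means roughly that they do not concentrate on orbits of intermediate groups. Oh [Oh] compared the main term with the Hardy–Littlewood prediction.
- Gan–Oh [GaO] and Benoist–Oh [BO] gave effective results for special sequences of $m$.
- Einsiedler, Margulis and Venkatesh [EMV, §17] obtained power savings for stabilizers with finite centralizer and no compact factors, and for $m$ with bounded square part. They note that trivectors in six variables fall outside their hypotheses.
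- The adelic theorems of Gorodnik–Oh [GO] and of [EMMV] allow compact factors. The counting results of [GO] and the effective theorem of [EMMV] require maximality.
- The strongest general dynamical results I know are those of Wieser [W], for real orbits with arbitrary centralizer, and of Einsiedler–Lindenstrauss–Mohammadi–Wieser [ELMW], for adelic orbits with $G$ anisotropic. Their errors are expressed through the least complexity of an intermediate orbit. To apply them to Linnik's problem one must still prove non-focusing.

This paper proves quantitative non-focusing, without classifying intermediate groups.

### 1.2. Setting

As in [EO], we allow closed orbits that are not hypersurfaces. Let $G$ be a connected, simply connected, semisimple $\mathbb Q$-group acting linearly, on the right, on $V=\mathbb A^n$. Let $C\subset V$ be a closed, $G$-stable, geometrically integral cone over $\mathbb Q$, of dimension $r+1\ge2$. The main case is $C=V$. Let $f$ be an integral form of degree $d$ that is $G$-invariant on $C$. Define the schemes
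$$X_m=C\cap\{f=m\},\qquad D=X_0,\qquad C_f=C\smallsetminus D .$$

**Standing assumptions.** The set $X_1(\mathbb C)$ is a single orbit, the stabilizers $H_x$ of points $x\in C_f$ are connected and semisimple, and $D$ is geometrically integral. Moreover, at least one of the following holds:

**(A)** $G(\mathbb C)$ has a dense orbit in $D(\mathbb C)$;

**(B)** the stabilizers $H_x$ have finite centralizer in $G$.

Maximal stabilizers satisfy (B), while (A) allows infinite centralizers. If $C=V$, then $D$ is automatically integral, and the stabilizers are automatically connected when $D$ has rational singularities (§7.1).

Fix a real orbit $X^+=v_0G(\mathbb R)\subset X_1(\mathbb R)$ and put $H=H_{v_0}$. The orbit is open, so we may take $v_0$ to have algebraic coordinates. Throughout, $m\ge1$ is an integer and $\lambda=m^{1/d}$.

The level sets carry an invariant volume form $\eta$, homogeneous of some weight $a$ (§2). For $C=V$ we have $\eta=dx_1\cdots dx_n/df$ and $a=n-d$. Let $\mu_v=|\eta|_v$ be the resulting measure on $X_m(\mathbb Q_v)$. Write $\operatorname{vol}$ for $\mu_\infty$ on $X^+$, and put $\mu_{\rm fin}=\prod_p\mu_p$. The singular series and its corrected version are
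$$\mathfrak S(m)=\mu_{\rm fin}\big(X_m(\widehat{\mathbb Z})\big),\qquad \mathfrak S^*(m)=\int_{X_m(\widehat{\mathbb Z})}\beta_m(\lambda v_0,z)\,d\mu_{\rm fin}(z).$$
Here $\beta_m$ is the Borovoi–Rudnick density, recalled in §2. It is uniformly bounded, and $\mathfrak S^*=\mathfrak S$ if $H$ is simply connected.

Let $\Gamma\subset G(\mathbb Q)$ be a congruence subgroup preserving $\mathbb Z^n$. For $x\in X_m(\mathbb Z)\cap\lambda X^+$, the weight of [EO] is
$$\omega(x\Gamma)=\frac{\text{covolume of }\Gamma\cap H_x\text{ in }H_x(\mathbb R)}{\text{covolume of }\Gamma\text{ in }G(\mathbb R)},$$
for Haar measures compatible with $\operatorname{vol}$. It extends additively to $\Gamma$-invariant sets.

Call a compact set $\Omega\subset X^+$ *regular* if the $\varepsilon$-neighbourhood of its boundary has volume $O(\varepsilon)$. Implied constants may depend on the fixed data, on $\Gamma$ and on $\Omega$. They never depend on $m$ or on the points being counted.

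### 1.3. Results

The first theorem replaces the non-focusing hypothesis by the size of one greatest common divisor.

**Theorem 1.** *Suppose $H(\mathbb R)$ has no compact factors. There are $k,\delta>0$ and an integer polynomial $P$, not identically zero on $D$, such that for regular $\Omega$ and every $x\in X_m(\mathbb Z)\cap\lambda X^+$,*
$$\left|\frac{\#(x\Gamma\cap\lambda\Omega)}{\omega(x\Gamma)}-\operatorname{vol}\Omega\right|\ll\min\left(1,\frac{\gcd(m,P(x))^k}{\lambda}\right)^{\delta}.$$

The main result has no hypothesis on the integer points.

**Theorem 2.** *Suppose $H(\mathbb R)$ has no compact factors. There is $\delta>0$ such that, for regular $\Omega$ and every $\Gamma$-invariant set $\mathcal O\subset X_m(\mathbb Z)\cap\lambda X^+$,*
$$\#(\mathcal O\cap\lambda\Omega)=\omega(\mathcal O)\operatorname{vol}\Omega+O(\lambda^{a-\delta})$$
*in each of the following cases:*

*(a) $D$ has rational singularities and $m$ is arbitrary;*

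*(b) $C=V$ and the squarefull part of $m$ is at most $m^\delta$.*

*In particular, in these cases*
$$\#(X_m(\mathbb Z)\cap\lambda\Omega)=\mathfrak S^*(m)\operatorname{vol}(\Omega)\,\lambda^a+O(\lambda^{a-\delta}).$$

Compact factors can be allowed at the cost of the rate. No splitting condition on $m$ is needed.

**Theorem 3.** *Suppose $D$ has rational singularities, and let $H(\mathbb R)$ be arbitrary. There is $\delta>0$ such that, for compact $\Omega\subset X^+$ with boundary of measure zero,*
$$\lambda^{-a}\,\#(X_m(\mathbb Z)\cap\lambda\Omega)=\mathfrak S^*(m)\operatorname{vol}\Omega+o\big(\mathfrak S(m)+m^{-\delta}\big)\qquad(m\to\infty).$$

Some hypothesis on $D$ or on $m$ is necessary.

**Theorem 4.** *There is a sextic form in $12$ variables, with $C=V$ and $H(\mathbb R)\cong\mathrm{SL}_2(\mathbb R)$, which satisfies the standing assumptions with (B), and for which*
$$\#(X_m(\mathbb Z)\cap\lambda\Omega)\sim\omega(X_m(\mathbb Z)\cap\lambda X^+)\operatorname{vol}\Omega$$
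*fails for some regular $\Omega$ of positive volume as $m$ runs through the squares of primes.*

Here is an application with infinite centralizer. Let $J$ be the lattice of Hermitian $3\times3$ matrices over the split composition ring of rank $1,2,4$ or $8$. It has a cubic norm $N$, an adjoint $\#$ and a trace pairing. On $\mathbb Z^2\oplus J^2$, of rank $n=14,20,32$ or $56$, Freudenthal's quartic is
$$f(s,t,A,B)=\big(st-(A,B)\big)^2+4sN(B)+4tN(A)-4(A^\#,B^\#).$$
Its values are $\equiv0,1\pmod 4$. Take $v_0=(1,1,0,0)$.

**Corollary 5.** *For these forms, for regular $\Omega\subset X^+$ and for all positive $m\equiv0,1\pmod4$,*
$$\#\{x\in\mathbb Z^n: f(x)=m,\ m^{-1/4}x\in\Omega\}=\mathfrak S(m)\,m^{n/4-1}\big(\operatorname{vol}\Omega+O(m^{-\delta})\big),$$
*and $\mathfrak S(m)\gg_\varepsilon m^{-\varepsilon}$.*

The case $n=20$ is that of trivectors in six variables. For trivectors in seven or eight variables, Theorem 2 removes the restriction on $m$ in [EMV] (§7.2).

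The exponents $\delta$ are not explicit, and I do not know whether the alternative "(A) or (B)" can be removed. For maximal $H$, the qualitative theorem of [EO] needs no assumption on $D$.

The dynamical input comes from [W] and [GO]. The new steps are Proposition 6, which bounds the height of every intermediate group in terms of $\gcd(m,P(x))$, and Proposition 7, which shows that this gcd is small for most of the mass on each individual level set. Lemma 9 removes the splitting condition.

## 2. Invariants, measures and unfolding

**Invariants.** A homogeneous invariant of degree $e$ on $C$ is constant on $X_1$, and $X_1$ is stable under the $d$-th roots of unity. So the invariant is zero unless $d\mid e$, and in that case it is a multiple of $f^{e/d}$. Thus
$$\mathbb Q[C]^G=\mathbb Q[f].\tag{1}$$

**The form $\eta$.** The map $f:C\to\mathbb A^1$ is flat. It is smooth on $C_f$ by homogeneity, and therefore smooth on $C^\circ=C_f\cup D_{\rm sm}$.

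Let $\eta_1$ be an invariant volume form on $X_1$ defined over $\mathbb Q$. The $d$-th roots of unity act on it by a character $\zeta\mapsto\zeta^b$. Hence $t^b\eta_1$ descends along $\mathbb G_m\times X_1\to C_f$, $(t,x)\mapsto tx$, to a relative volume form for $f$. Its divisor on $C^\circ$ is a multiple of the prime divisor $D=\operatorname{div}f$. Multiplying by a power of $f$ gives a nowhere vanishing relative form $\eta$ on $C^\circ$. It is homogeneous of some weight $a$, so $\mu_\infty(\lambda\Omega)=\lambda^a\operatorname{vol}\Omega$.

**Good primes.** Spread all the data out over $\mathbb Z[1/N_0]$. Let $p$ be large with $p\nmid m$. Then $X_m$ modulo $p$ is a homogeneous space with connected semisimple stabilizers. By Lang's theorem it has a point $z$, and it has exactly $|G(\mathbb F_p)|/|H_z(\mathbb F_p)|$ points. The order formula for finite semisimple groups gives
$$\mu_p(X_m(\mathbb Z_p))=1+O(p^{-2}).\tag{2}$$

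**Unfolding.** Write $[L]=L(\mathbb Q)\backslash L(\mathbb A)$, with its invariant probability measure, and write $\tau(L)$ for the Tamagawa number. Recall that $\tau(G)=1$.

For $\mathbf x\in X_m(\mathbb A)$, let $\beta_m(\mathbf x)$ be the sum of $\tau(H_x)$ over the $G(\mathbb Q)$-orbits of rational points $x$ in $\mathbf xG(\mathbb A)$. By Borovoi and Rudnick [BR, §§3–5], $\beta_m(\mathbf x)=|\operatorname{Pic}H_x|$ if there is such a point $x$. If $H$ is simply connected, every adelic orbit contains a rational point. Hence $0\le\beta_m\le|\pi_1(H(\mathbb C))|$, and $\beta_m\equiv1$ in the simply connected case.

For bounded compactly supported $F$ on $X_m(\mathbb A)$ and bounded $\psi$ on $[G]$, unfolding with Tamagawa measures gives
$$\int_{[G]}\psi(g)\sum_{x\in X_m(\mathbb Q)}F(xg)\,dg=\sum_{x\in X_m(\mathbb Q)/G(\mathbb Q)}\tau(H_x)\int_{H_x(\mathbb A)\backslash G(\mathbb A)}F(xg)\int_{[H_x]}\psi(hg)\,dh\,dg.\tag{3}$$
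For $\psi=1$ the right side is $\int F\beta_m\,d\mu_\infty\, d\mu_{\rm fin}$.

## 3. Heights of intermediate subgroups

Let $G$ act on $\mathfrak g=\operatorname{Lie}G$ and on $\bigwedge\mathfrak g$ by $wg=\operatorname{Ad}(g^{-1})w$. In each rational representation fix a rational basis, and use the maximum norms $\|\cdot\|_v$.

For a nonzero rational subspace $W\subset\mathfrak g$ and $g\in G(\mathbb A)$, put
$$\operatorname{ht}(W,g)=\prod_v\|wg_v\|_v ,$$
where $w$ is any nonzero rational vector in $\bigwedge^{\dim W}W$. By the product formula this does not depend on $w$.

Given an integer polynomial $P$ and $z\in X_m(\widehat{\mathbb Z})$, put
$$\Delta_p(z)=\max\big(|m|_p,|P(z_p)|_p\big)^{-1},\qquad \Delta(z)=\prod_p\Delta_p(z).$$
For $z\in X_m(\mathbb Z)$ this is $\gcd(m,P(z))$.

**Proposition 6.** *No proper rational ideal of $\mathfrak g$ contains $\operatorname{Lie}H$. There are $k\ge1$ and an integer polynomial $P$, not identically zero on $D$, with the following property. Let $x\in X_m(\mathbb Q)$ and $g\in G(\mathbb A)$ satisfy $xg=(\lambda v_0,z)$ with $z\in X_m(\widehat{\mathbb Z})$. Put*
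$$R(z)=\lambda\,\Delta(z)^{-k}.$$
*Then:*

*(i) $\operatorname{ht}(\mathfrak m,g)\gg R(z)$ for every proper rational subalgebra $\mathfrak m\supset\operatorname{Lie}H_x$;*

*(ii) $\operatorname{ht}(W,g)\gg\min(1,R(z))$ for every nonzero $H_x$-stable rational subspace $W\subset\mathfrak g$.*

In the proof, $c_p$ denotes positive constants that depend only on the fixed data and equal $1$ for almost all $p$. Since $H_x$ is connected and semisimple, it fixes the vector $w$ attached to any $H_x$-stable subspace.

### Proof under (A)

We use modules of covariants, in the spirit of Kostant [Ko]. Let $E$ be a rational representation with $E^G=0$, and let $\mathcal M$ be the graded module of equivariant polynomial maps $C\to E$. By (1) and Hilbert's theorem, $\mathcal M$ is finitely generated over $\mathbb Q[f]$. It is torsion-free, hence free. Choose a homogeneous basis $\Phi_1,\dots,\Phi_q$ with integer coefficients. Its degrees satisfy $d_i\ge1$, because $E^G=0$.

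For $x\in C_f(\mathbb C)$ with $f(x)=t$, complete reducibility gives
$$\mathcal M_{\mathbb C}/(f-t)\mathcal M_{\mathbb C}=(\mathbb C[X_t]\otimes E)^G\cong E_{\mathbb C}^{H_x},$$
the last map being evaluation at $x$. So the vectors $\Phi_i(x)$ form a basis of $E_{\mathbb C}^{H_x}$.

*The $\Phi_i$ remain linearly independent at a point $y$ of the dense orbit in $D$.* Indeed, if $\sum u_i\Phi_i(y)=0$ with $u_i\in\mathbb C$, then $\sum u_i\Phi_i$ vanishes on $D$ by equivariance. Since $D$ is reduced, this map lies in $f\mathcal M_{\mathbb C}$. Hence all $u_i=0$.

This gives the first assertion. If a proper rational ideal $\mathfrak n$ contained $\operatorname{Lie}H$, then $E=\mathfrak g/\mathfrak n$ would have $q=\dim E$. The determinant of $\Phi_1,\dots,\Phi_q$ would be an invariant of positive degree not vanishing on $D$, contrary to (1).

Now write $\bigwedge\mathfrak g=(\bigwedge\mathfrak g)^G\oplus E$. The common zeros of the $q\times q$ minors of $(\Phi_1,\dots,\Phi_q)$ form a proper closed subset of $D$. Let $P$ be a minor that is not identically zero on $D$. By the Nullstellensatz, some $f^k$ lies in the ideal of $\mathbb Q[C]$ generated by the minors. So for $z_p\in X_m(\mathbb Z_p)$, some minor has absolute value at least $c_p\Delta_p(z)^{-k}$ at $z_p$.

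Let $w\in E(\mathbb Q)$ be nonzero and fixed by $H_x$. After scaling, $w=\sum u_i\Phi_i(x)$ with coprime integers $u_i$. By Cramer's rule,
$$\|wg_p\|_p=\Big\|\sum u_i\Phi_i(z_p)\Big\|_p\ge c_p\Delta_p(z)^{-k}.$$
At the real place, the independence of the $\Phi_i(v_0)$ gives
$$\|wg_\infty\|_\infty=\Big\|\sum u_i\lambda^{d_i}\Phi_i(v_0)\Big\|_\infty\gg\lambda .$$
Therefore $\prod_v\|wg_v\|_v\gg R(z)$.

Let $W$ be an $H_x$-stable rational subspace. If $W$ is not an ideal, the vector attached to it has a nonzero $H_x$-fixed projection to $E$, so $\operatorname{ht}(W,g)\gg R(z)$. If $W$ is an ideal, then $\operatorname{ht}(W,g)=\operatorname{ht}(W,1)\ge1$. The subalgebras in (i) are not ideals, so (i) and (ii) follow. ∎

### Proof under (B)

A proper ideal cannot contain $\operatorname{Lie}H$, since the complementary ideal would centralize $H$.

By [EMV, §1.2 and Appendix A], applied to $H(\mathbb C)\subset G(\mathbb C)$, only finitely many proper complex subalgebras $\mathfrak l$ contain $\operatorname{Lie}H$, and all of them are semisimple. Being finite in number, they are defined over $\overline{\mathbb Q}$.

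Let $B$ be the quadratic form on $\bigwedge\mathfrak g$ induced by the Killing form. The Killing form of $\mathfrak g$ is nondegenerate on each $\mathfrak l$. So we can choose $u_{\mathfrak l}\in\bigwedge^{\dim\mathfrak l}\mathfrak l$ with $B(u_{\mathfrak l})=1$. The rule $v_0s\mapsto u_{\mathfrak l}s$ defines an equivariant morphism
$$\Psi=\Psi^{\mathfrak l}:X_1\to\textstyle\bigwedge\mathfrak g$$
over $\overline{\mathbb Q}$. It is not constant, since $\mathfrak l$ is not an ideal.

Write $\Psi$ as the restriction of a sum $\Psi_0+\dots+\Psi_e$, where $\Psi_j$ is a homogeneous polynomial map of degree $j$ and $e\ge1$ is minimal. Then $\Psi_e$ does not vanish identically on $D$. Otherwise it would be divisible by $f$ on $C$, and $e$ could be lowered.

For each $\mathfrak l$ choose a coordinate of $\Psi_e$ that is nonzero on $D$. Let $P$ be the product of all these coordinates and their Galois conjugates, scaled to have integer coefficients. Since $D$ is geometrically irreducible, $P$ is nonzero on $D$.

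Fix embeddings $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, and let $z_p\in X_m(\mathbb Z_p)$. From $B(\Psi)=1$ we get $\|\Psi(z_p/\lambda)\|_p\ge c_p$. We also have
$$\Psi_e(z_p)=\lambda^e\Psi(z_p/\lambda)-\sum_{j<e}\lambda^{e-j}\Psi_j(z_p).$$
Since $|m|_p\le|\lambda|_p\le1$, these two facts give
$$|\lambda|_p\,\|\Psi(z_p/\lambda)\|_p\ge c_p\max\big(|m|_p,|P(z_p)|_p\big).\tag{4}$$

Let $\mathfrak m$ be as in (i), with attached rational vector $w$. Write $x/\lambda=v_0s$ with $s\in G(\overline{\mathbb Q})$. Then $\mathfrak m=\mathfrak ls$ for one of the $\mathfrak l$, so $w=t\,\Psi(x/\lambda)$ with $t^2=B(w)\in\mathbb Q^\times$. We have $\prod_v|t|_v=1$ and $\prod_p|\lambda|_p=\lambda^{-1}$. By (4),
$$\operatorname{ht}(\mathfrak m,g)=\|u_{\mathfrak l}\|_\infty\prod_p\|\Psi(z_p/\lambda)\|_p\gg\lambda\,\Delta(z)^{-1}.$$
This is (i) with $k=1$.

For (ii), let $w$ be attached to $W$. If all invariants of positive degree vanished at $w$, then by Kempf's theorem [Ke] the stabilizer of $w$ would lie in a proper parabolic subgroup. That subgroup would contain $H_x$, which is impossible because its Lie algebra is not semisimple. So $I(w)\ne0$ for some $I$ in a fixed finite set of homogeneous generators of the rational invariants. Then
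$$1=\prod_v|I(wg_v)|_v\ll\operatorname{ht}(W,g)^{\deg I}.\qquad∎$$

## 4. The gcd is usually small

Fix $P$ and $k$ as in Proposition 6. Let $m_2$ denote the squarefull part of $m$.

**Proposition 7.** *There are $s,A>0$ such that the following hold.*

*(a) If $D$ has rational singularities, then $\int_{X_m(\mathbb Z_p)}\Delta_p^s\,d\mu_p\ll1$ uniformly in $p$ and $m$, and*
$$\int_{X_m(\widehat{\mathbb Z})}\Delta^s\,d\mu_{\rm fin}\ll_\varepsilon m^\varepsilon .$$

*(b) If $C=V$, the last integral is $\ll_\varepsilon m^\varepsilon m_2^A$.*

The proof uses resolution of singularities in the manner of Igusa and Denef [De]. For the relation between rational singularities and bounded local densities, compare Aizenbud and Avni [AA].

*Proof.* **Step 1: a resolution.** Choose a projective log resolution $\pi:Y\to C$ of $f$ and of the ideal $(f,P)$, defined over $\mathbb Q$, which is an isomorphism over $C_f$. Let $E_i$ be the components of $\pi^{-1}D$, with $E_0$ the strict transform of $D$. Write
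$$\operatorname{div}(f\circ\pi)=\sum N_iE_i,\qquad \operatorname{div}\pi^*(df\wedge\eta)=\sum(A_i-1)E_i,\qquad (f,P)\mathcal O_Y=\mathcal O_Y\Big(-\sum b_iE_i\Big).$$
Then $N_0=A_0=1$ and $b_0=0$, and the $E_i$ with $i\ne0$ are exceptional. Choose $s>0$ with $sb_i\le1/2$ for all $i$.

We claim that in case (a),
$$A_i\ge N_i+1\qquad(i\neq0).\tag{5}$$
Here $D$ is normal and Cohen–Macaulay. So $C$ is Cohen–Macaulay and regular in codimension one, hence normal. The forms $df\wedge\eta$ and $\eta|_D$ trivialize $K_C$ and $K_D$. Rational singularities with Cartier canonical divisor are canonical [KoM, Corollary 5.24]. By inversion of adjunction [KoM, Theorem 5.50], the pair $(C,D)$ is purely log terminal. This says that the discrepancies $A_i-1-N_i$ of the exceptional divisors exceed $-1$, which is (5).

**Step 2: large primes dividing $m$.** For large $p$ the resolution has good reduction, and each point of $X_m(\mathbb Z_p)$ lifts uniquely to $Y(\mathbb Z_p)$. Its reduction lies on exactly those $E_i$ with $i$ in some nonempty set $I$. For a given $I$ there are $O(p^{r+1-|I|})$ possible reductions.

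Each corresponding residue disc has $r+1$ coordinates ranging over $p\mathbb Z_p$. They include equations $y_i$ for the $E_i$ with $i\in I$, and
$$f=u\prod_{i\in I}y_i^{N_i},\qquad |df\wedge\eta|=\prod_{i\in I}|y_i|^{A_i-1}|dy|,\qquad \Delta_p=\prod_{i\in I}|y_i|^{-b_i},$$
with $u$ a unit. Fix $j\in I$. Absorbing $(u/u(0))^{1/N_j}$ into $y_j$, we may assume that $u$ is constant.

Consider the part of the fibre $f=m$ on which $\operatorname{ord}_py_i=k_i\ge1$ for $i\in I$. It is empty unless $\sum N_ik_i=\operatorname{ord}_p(m/u)$. For given values of the other coordinates there are at most $N_j$ values of $y_j$, and $\partial f/\partial y_j=N_jm/y_j$. Integrating over the other coordinates, we find that this part has measure
$$\ll p^{-(r+1-|I|)}\prod_{i\in I}p^{-k_i(A_i-N_i)}.$$
Summing over the discs gives
$$\int_{X_m(\mathbb Z_p)}\Delta_p^s\,d\mu_p\ll\sum_{I}\ \sum_{\substack{k_i\ge1\ (i\in I)\\ \sum N_ik_i=\operatorname{ord}_pm}}\ \prod_{i\in I}p^{-k_i(A_i-N_i-sb_i)}.\tag{6}$$

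**Step 3: small primes.** For each of the finitely many remaining primes, cover the compact set $\pi^{-1}(C(\mathbb Z_p))$ by finitely many small charts. On a chart meeting $\pi^{-1}D$, the formulas of Step 2 hold up to constant factors, with a constant $u\in\mathbb Q_p^\times$. Its contribution therefore satisfies (6), with $\operatorname{ord}_pm$ shifted by a constant. On the other charts $f$ is a submersion bounded away from zero, and the contribution is $O(1)$.

**Step 4: summation.** In case (a), (5) gives $A_i-N_i-sb_i\ge1/2$ for $i\neq0$. The factor with $i=0$ equals $1$, and $k_0$ is determined by the other $k_i$. So (6) is bounded uniformly in $p$ and $m$. Together with (2), this proves the local bound. It also shows that the product over all primes is $\ll c^{\#\{p\mid m\}}\ll_\varepsilon m^\varepsilon$, for some constant $c$.

In case (b), the right side of (6) is always $\ll p^{A\operatorname{ord}_pm}$ for a suitable $A$. Suppose $p$ is large and divides $m$ exactly once. Then only terms with $I=\{i\}$ and $N_i=k_i=1$ occur. Since $V$ is smooth, $A_i\ge2$ for $i\ne0$, so these terms are bounded. Taking the product over $p$ proves (b). ∎

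## 5. Proofs of Theorems 1 and 2

For $x\in X_m(\mathbb Q)$, let $\widetilde H_x$ be the simply connected cover of $H_x$. For $g\in G(\mathbb A)$, let $\nu_{x,g}$ be the image in $[G]$ of the probability measure on $[\widetilde H_x]$ under $h\mapsto hg$.

Call a place $v$ *good for $x$* if every $\mathbb Q_v$-simple factor of $H_x$ is isotropic. The next lemma is a form of the standard Dani–Margulis argument.

**Lemma 8.** *Given a place $v$ and $c,\varepsilon>0$, there is a compact set $\mathcal K\subset[G]$ with the following property. If $v$ is good for $x$, and $\operatorname{ht}(W,g)\ge c$ for all nonzero $H_x$-stable rational subspaces $W$, then $\nu_{x,g}(\mathcal K)\ge1-\varepsilon$.*

*Proof.* Let $\mathcal K_\rho$ be the set of points of $[G]$ at which every rational line in $\mathfrak g$ has height at least $\rho$. It is compact by Mahler's criterion.

Up to bounded factors, the heights of subspaces are the covolumes of the primitive submodules of the associated $\mathbb Z$-lattice (if $v=\infty$) or $\mathbb Z[1/v]$-lattice. The non-divergence theorems of Kleinbock–Margulis [KlM] and Kleinbock–Tomanov [KT] therefore give $\rho=\rho(v,c,\varepsilon)$ with the following property. Let $u(t)$ be a unipotent one-parameter subgroup of $G(\mathbb Q_v)$, let $h\in G(\mathbb A)$, and let $B\subset\mathbb Q_v$ be a ball. If
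$$\sup_{t\in B}\operatorname{ht}(W,hu(t)g)\ge c\quad\text{for all nonzero rational }W,\tag{7}$$
then $hu(t)g\in\mathcal K_\rho$ for all $t\in B$ outside a set of relative measure at most $\varepsilon$.

Choose $u$ in $\widetilde H_x(\mathbb Q_v)$, nontrivial in every simple factor. It acts ergodically on $[\widetilde H_x]$, by the Mautner phenomenon and strong approximation.

If $W$ is $H_x$-stable, then (7) holds for $W$ and all $h\in\widetilde H_x(\mathbb A)$, by hypothesis. Suppose $W$ is not $H_x$-stable. The conjugates of $u$ generate a Zariski dense subgroup of $\widetilde H_x$. So the polynomial $t\mapsto wh_vu(t)g_v$ is nonconstant, and hence unbounded, unless $h_v$ lies in a proper Zariski closed subset.

There are countably many $W$, and for given $h$ only finitely many satisfy $\operatorname{ht}(W,hg)<c$. Thus for almost every $h$, (7) holds for all large balls centred at $0$. The pointwise ergodic theorem gives $\nu_{x,g}(\mathcal K_\rho)\ge1-\varepsilon$. ∎

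In the rest of this section $H(\mathbb R)$ has no compact factors. By Proposition 6, $H$ projects nontrivially to each $\mathbb Q$-simple factor of $G$, so these factors are noncompact over $\mathbb R$. By strong approximation, the closure $K$ of $\Gamma$ in the finite adelic group is compact and open, and $[G]/K=\Gamma\backslash G(\mathbb R)$. This space is connected, since $G$ is simply connected.

We use the main theorem of [W].

**Wieser's theorem.** *There are $\delta_0>0$ and a Sobolev norm $\mathcal S$, dominating the supremum norm, with the following property. Let $\nu$ be the invariant probability measure on a periodic orbit $Z=\Gamma gH(\mathbb R)^0$. Suppose that $\operatorname{ht}(\operatorname{Lie}M,(g,1))\ge T$ for every proper connected $\mathbb Q$-subgroup $M\supset gHg^{-1}$ whose radical is unipotent. Then for $\psi\in C_c^\infty(\Gamma\backslash G(\mathbb R))$,*
$$\Big|\nu(\psi)-\int\psi\Big|\ll T^{-\delta_0}\operatorname{minht}(Z)\,\mathcal S(\psi).$$

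Here $\operatorname{minht}(Z)$ is the least height in the cusp of a point of $Z$. It is bounded if $Z$ meets a fixed compact set. Our $\operatorname{ht}$ agrees with Wieser's discriminant up to bounded factors.

*Proof of Theorem 1.* Put $\theta=\min(1,R(x)^{-1})$. Let $g\in G(\mathbb R)$ satisfy $xg=\lambda v_0$. Then $gHg^{-1}=H_x$, and $Z=\Gamma gH(\mathbb R)^0$ is periodic. By strong approximation for $\widetilde H_x$, the image of $\nu_{x,(g,1)}$ in $[G]/K$ is supported on $Z$.

Suppose $R(x)\ge1$. Then Proposition 6(ii) and Lemma 8 give $\operatorname{minht}(Z)\ll1$. By Proposition 6(i) and Wieser's theorem,
$$\Big|\nu(\psi)-\int\psi\Big|\ll\theta^{\delta_0}\mathcal S(\psi).\tag{8}$$
If $R(x)<1$, then (8) is trivial. The invariant probability measure $\nu_x$ on $\Gamma gH(\mathbb R)$ is a convex combination of such measures $\nu$, so it also satisfies (8).

We now unfold and smooth as in [EO, §2]. For bounded $\Omega'\subset X^+$, put
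$$F_{\Omega'}(s)=\#\{x'\in x\Gamma:x's\in\lambda\Omega'\}.$$
Then
$$\int_{\Gamma\backslash G(\mathbb R)}F_{\Omega'}\,\psi=\omega(x\Gamma)\int_{v_0s\in\Omega'}\nu_x\big(\psi(\,\cdot\,s)\big)\,d\operatorname{vol}(v_0s).\tag{9}$$

Let $U$ be a symmetric $\varepsilon$-neighbourhood of $1$ in $G(\mathbb R)$. Put $\Omega^+=\Omega U$ and $\Omega^-=\bigcap_{u\in U}\Omega u$. Choose $\psi\ge0$ supported in $\Gamma U$, with integral $1$, such that $\mathcal S(\psi(\,\cdot\,s))\ll\varepsilon^{-L}$ for bounded $s$ and a fixed $L$. Then
$$\int F_{\Omega^-}\psi\le\#(x\Gamma\cap\lambda\Omega)\le\int F_{\Omega^+}\psi .$$
By (8), (9) and the regularity of $\Omega$, both bounds equal
$$\omega(x\Gamma)\big(\operatorname{vol}\Omega+O(\varepsilon+\varepsilon^{-L}\theta^{\delta_0})\big).$$
Take $\varepsilon\asymp\theta^{\delta_0/(L+1)}$. ∎

*Proof of Theorem 2.* Let $\phi$ be a $K$-invariant function on $X_m(\widehat{\mathbb Z})$. Apply (3) with $\psi=1$ and $F=1_{\lambda\Omega'}\otimes\phi$, and compare with (9). This gives the mass formula
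$$\sum_{x\Gamma\subset X_m(\mathbb Z)\cap\lambda X^+}\omega(x\Gamma)\phi(x)=\lambda^a\int_{X_m(\widehat{\mathbb Z})}\beta_m(\lambda v_0,z)\,\phi(z)\,d\mu_{\rm fin}(z).\tag{10}$$
In particular, the total weight is $\lambda^a\mathfrak S^*(m)$.

The exponent in Theorem 1 may be decreased, so choose an admissible exponent $\delta_1$ with $k\delta_1\le s$. Put
$$\phi(z)=\int_K\Delta(z\kappa)^s\,d\kappa,$$
for the Haar probability measure on $K$. The set $x\Gamma$ is dense in $xK$, and $\Delta$ is locally constant. So each orbit has a representative $x$ with $\Delta(x)^s\le\phi(x)$.

Apply Theorem 1 to these representatives and sum. By (10) and the boundedness of $\beta_m$,
$$\big|\#(\mathcal O\cap\lambda\Omega)-\omega(\mathcal O)\operatorname{vol}\Omega\big|\ll\lambda^{-\delta_1}\sum_{x\Gamma}\omega(x\Gamma)\phi(x)\ll\lambda^{a-\delta_1}\int_{X_m(\widehat{\mathbb Z})}\Delta^s\,d\mu_{\rm fin}.$$
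Proposition 7 gives both cases, for $\delta$ small enough. ∎

## 6. Compact factors: proof of Theorem 3

In this section $D$ has rational singularities. There need not be one place that is good for all $x$. We show that a fixed finite set of primes serves for most of the mass, whatever $m$ is.

**Lemma 9.** *There are $c>0$ and infinitely many primes $\ell$ such that, for every $m$,*
$$\mu_\ell\{z\in X_m(\mathbb Z_\ell):H_z\text{ is quasi-split over }\mathbb Q_\ell\}\ge c\,\mu_\ell(X_m(\mathbb Z_\ell)).$$

*Proof.* If $\ell$ is large and $\ell\nmid m$, every $H_z$ has a reductive model over $\mathbb Z_\ell$ and is quasi-split. It remains to treat $\ell\mid m$. By Proposition 7(a), it suffices to bound the left side below by a positive constant.

Let $\mathcal A$ be the strict henselization of the local ring of $C$ at the generic point of $D$. It is a discrete valuation ring with uniformizer $f$ and algebraically closed residue field of characteristic zero. By Lang's theorem the field $\mathcal A[1/f]$ is $C_1$. By Steinberg's theorem, the stabilizer of the generic point of $C$ has a Borel subgroup over this field; see [Se, II.3.3 and III.2].

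Hence there is an étale morphism $U\to C^\circ$ of finite type, whose image meets $D$, such that the stabilizer group scheme has a Borel subgroup over $U\cap\{f\ne0\}$. Spread $U\to C^\circ$ out over $\mathbb Z[1/N_0]$.

Choose a number field over which a geometric component of $U\cap\{f=0\}$ is defined. Let $\ell$ be a large prime that splits completely in it. The fibres of $U\to C^\circ$ have bounded size. So by the Lang–Weil estimate, the image of $U(\mathbb F_\ell)$ contains $\gg\ell^r$ points of $D_{\rm sm}(\mathbb F_\ell)$.

Since $f$ is smooth at these points and $\ell\mid m$, each of them has a residue disc in $X_m(\mathbb Z_\ell)$ of measure $\ell^{-r}$. By Hensel's lemma, every $z$ in such a disc lifts to $U(\mathbb Z_\ell)$. As $f(z)\ne0$, the group $H_z$ has a Borel subgroup over $\mathbb Q_\ell$. ∎

We use the following consequence of [GO, Theorem 1.7].

**Gorodnik–Oh theorem.** *Suppose that one place is good for all $x_i$, and that $\nu_{x_i,g_i}$ converges to a probability measure $\nu$. Fix a compact open subgroup $K$ of the finite adelic group. After passing to a subsequence, there are a connected $\mathbb Q$-subgroup $M$ and elements $\gamma_i\in G(\mathbb Q)$, $h_i\in\widetilde H_{x_i}(\mathbb A)$ such that $\gamma_iH_{x_i}\gamma_i^{-1}\subset M$ and $\gamma_ih_ig_i$ is bounded. If $M=G$, then $\nu$ agrees with Haar measure on $K$-invariant functions.*

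*Proof of Theorem 3.* Choose $K$ preserving $\widehat{\mathbb Z}^n$. Fix $\varepsilon>0$. Choose a neighbourhood $U$ of $1$ in $G(\mathbb R)$ and sets $\Omega^\pm$ as in §5, with $\operatorname{vol}(\Omega^+\smallsetminus\Omega^-)<\varepsilon$. Let $\psi\ge0$ be a continuous $K$-invariant function on $[G]$, with integral $1$, supported in the image of $U\times K$.

Then $\#(X_m(\mathbb Z)\cap\lambda\Omega)$ lies between the two values of (3) obtained by taking $F$ to be the indicator function of $\lambda\Omega^\pm\times X_m(\widehat{\mathbb Z})$.

**Claim.** *Fix a prime $\ell$. For all large $m$, we have $|\nu_{x,g}(\psi)-1|\le\varepsilon$ whenever $xg\in\lambda\Omega^+\times\{z\}$ with $z\in X_m(\widehat{\mathbb Z})$, the group $H_{z_\ell}$ is quasi-split, and $R(z)\ge\lambda^{1/2}$.*

Suppose not, and take counterexamples $(x_i,g_i)$ with $m_i\to\infty$. The prime $\ell$ is good for each $x_i$, since $H_{x_i}$ is conjugate over $\mathbb Q_\ell$ to a quasi-split group. Proposition 6 applies, because multiplying $g_i$ on the right by a bounded real element changes heights by bounded factors.

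By Proposition 6(ii) and Lemma 8, a subsequence of $\nu_{x_i,g_i}$ converges to a probability measure. Take $M,\gamma_i,h_i$ from the Gorodnik–Oh theorem. The rational subalgebra $\mathfrak m_i=(\operatorname{Lie}M)\gamma_i$ contains $\operatorname{Lie}H_{x_i}$, and
$$\operatorname{ht}(\mathfrak m_i,g_i)=\operatorname{ht}(\mathfrak m_i,h_ig_i)=\operatorname{ht}(\operatorname{Lie}M,\gamma_ih_ig_i)\ll1 .$$
Since $R(z_i)\to\infty$, Proposition 6(i) forces $M=G$. Thus $\nu_{x_i,g_i}(\psi)\to1$, a contradiction. This proves the claim.

The innermost integral in (3) satisfies
$$\int_{[H_x]}\psi(hg)\,dh=\int_{[H_x]}\nu_{x,hg}(\psi)\,dh .$$
Indeed, the integrand on the right is well defined because $H_x(\mathbb Q)$ acts on $\widetilde H_x$ by rational automorphisms, and both sides integrate $\psi(\,\cdot\,g)$ against an invariant probability measure on $[H_x]$. Since $xhg=xg$, the claim applies to this integral as well.

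Take primes $\ell_1,\dots,\ell_j$ from Lemma 9, with $j$ so large that $(1-c)^j\|\psi\|_\infty<\varepsilon$. For large $m$, the innermost integral is within $\varepsilon$ of $1$ unless $z$ lies in one of two sets:

- the set where none of the $H_{z_{\ell_i}}$ is quasi-split, which has measure at most $(1-c)^j\mathfrak S(m)$ because $\mu_{\rm fin}$ is a product measure;
- the set where $\Delta(z)>\lambda^{1/(2k)}$, which has measure $O(m^{-2\delta})$ for a fixed $\delta>0$, by Proposition 7(a).

On these sets we bound the integral by $\|\psi\|_\infty$. Since $\beta_m$ is bounded, (3) gives, for large $m$,
$$\lambda^{-a}\#(X_m(\mathbb Z)\cap\lambda\Omega)=\mathfrak S^*(m)\operatorname{vol}\Omega+O\big(\varepsilon\,\mathfrak S(m)+\|\psi\|_\infty m^{-2\delta}\big).$$
The implied constant does not depend on $\varepsilon$, so the theorem follows. ∎

## 7. Examples

### 7.1. Checking the hypotheses when $C=V$

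Every irreducible factor of $f$ is $G$-invariant. So $f$ is absolutely irreducible by (1), and $D$ is integral.

By Saito's theorem [Sa], $D$ has rational singularities if and only if all roots of $b_f(s)/(s+1)$ are less than $-1$. Here $b_f$ is the Bernstein–Sato polynomial.

In that case the stabilizers are connected. Indeed, $D$ is normal, so a general plane section of $\mathbb P(D)$ is a smooth curve. By Zariski's theorems [Di, Chapter 4], the complement of $\mathbb P(D)$ has fundamental group $\mathbb Z/d$. Its connected $d$-fold cover $X_1(\mathbb C)$ is therefore simply connected. Hence the covering $H^0\backslash G\to H\backslash G$ is trivial.

### 7.2. Non-maximal stabilizers

In the following table, the stabilizers are taken from Sato–Kimura [SK]. The last column gives the largest root of $b_f(s)/(s+1)$, from Kimura's tables [Ki].

| $G$ and $V$ | $n$ | $d$ | type of $H$ | case | root |
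|---|---|---|---|---|---|
| $\mathrm{Sp}_6$, $\bigwedge^3_0$ | 14 | 4 | $A_2$ | (A) | $-2$ |
| $\mathrm{SL}_6$, $\bigwedge^3$ | 20 | 4 | $A_2\times A_2$ | (A) | $-5/2$ |
| $\mathrm{Spin}_{12}$, half-spin | 32 | 4 | $A_5$ | (A) | $-7/2$ |
| $E_7$, minuscule | 56 | 4 | $E_6$ | (A) | $-11/2$ |
| $\mathrm{SL}_7$, $\bigwedge^3$ | 35 | 7 | $G_2$ | (B) | $-2$ |
| $\mathrm{SL}_8$, $\bigwedge^3$ | 56 | 16 | $A_2$ | (B) | $-3/2$ |
| $\mathrm{Spin}_{14}$, half-spin | 64 | 8 | $G_2\times G_2$ | (B) | $-5/2$ |

The first four rows are Freudenthal's quartics. To check (A), recall that the smooth locus of $\mathbb P(D)$ is a single orbit [LM]. It contains the class of $y=(0,0,0,I)$. The one-parameter subgroup
$$(s,t,A,B)\mapsto(u^{-3}s,\ u^3t,\ u^{-1}A,\ uB)$$
of $G$ multiplies $y$ by $u$. So the orbit of $y$ is dense in $D$.

Thus Theorem 3 applies to every rational form of these representations and to every real orbit. This includes trivectors in seven variables with compact stabilizer $G_2$. Theorem 2(a) applies whenever $H(\mathbb R)$ has no compact factors.

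*Proof of Corollary 5.* The stabilizer of $(1,1,0,0)$ is the split simply connected group $\mathrm{SL}_3$, $\mathrm{SL}_3\times\mathrm{SL}_3$, $\mathrm{SL}_6$ or $E_6$. So Theorem 2(a) applies, with $\mathfrak S^*=\mathfrak S$. It remains to prove the lower bound for $\mathfrak S(m)$.

For large $p\mid m$, the Lang–Weil estimate for $D_{\rm sm}$ and Hensel's lemma give $\mu_p(X_m(\mathbb Z_p))\ge1/2$.

For the small primes, let $t\in\{0,1\}$ satisfy $m\equiv t\pmod4$. The point
$$\big(1,\ t,\ 0,\ \operatorname{diag}(1,1,(m-t)/4)\big)$$
lies on $X_m$, and the partial derivative of $f$ in the last diagonal entry equals $4$ there. By Hensel's lemma, $\mu_p(X_m(\mathbb Z_p))\ge p^{-5(n-1)}$.

Together with (2), these bounds give $\mathfrak S(m)\gg2^{-\#\{p\mid m\}}\gg_\varepsilon m^{-\varepsilon}$. ∎

### 7.3. Focusing does occur

*Proof of Theorem 4.* Let $V$ be the space of $3\times4$ matrices, and let $Q=\operatorname{diag}(1,1,-1,1)$. Write $y_j(x)$ for the minor of $x$ obtained by deleting column $j$. Put
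$$f(x)=-\det(xQx^t)=q(y(x)),\qquad q(y)=y_1^2+y_2^2-y_3^2+y_4^2 .$$

By Witt's theorem, $G=\mathrm{SL}_3\times\mathrm{Spin}(Q)$ is transitive on $X_1(\mathbb C)$. The stabilizer of $v_0=(I_3\,|\,0)$ is $\mathrm{Spin}(2,1)\cong\mathrm{SL}_2$. Under it, $\mathfrak g$ is a sum of irreducible representations of dimensions $3,5,3,3$, so (B) holds. Here $d=a=6$, and $\lambda^a=m$.

Let $m=p^2$ with $p$ a large prime.

*The expected main term is $O(m\operatorname{vol}\Omega)$.* The image of Haar measure on $V(\mathbb Z_p)$ under $x\mapsto y(x)$ is $\mathrm{GL}_4(\mathbb Z_p)$-invariant. So it has constant density on each shell $\|y\|_p=p^{-j}$. The density is $O(1)$ for $j=0$. It is $O(p^2)$ for $j=1$, because that shell has volume $\asymp p^{-4}$, while a $3\times4$ matrix over $\mathbb F_p$ has rank at most $2$ with probability $O(p^{-2})$.

The set $q(y)=p^2$ meets only these two shells. Its measures in them, for $|dy/dq|$, are $O(1)$ and $O(p^{-2})$ respectively. Hence $\mu_p(X_m(\mathbb Z_p))\ll1$.

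The other primes contribute $O(1)$, by (2) and Step 3 of Proposition 7. By (10), there is a constant $c_1$ such that
$$\omega(X_m(\mathbb Z)\cap\lambda X^+)\le c_1m .$$

*A fixed null set carries $\gg m$ points.* Fix a compact ball $\Omega_0\subset\mathrm{SL}_3(\mathbb R)$, and put $Z=\{(A\,|\,0):A\in\Omega_0\}\subset X^+$. An integer matrix $A$ of determinant $p$ gives a point $(A\,|\,0)\in X_m(\mathbb Z)$, and $\lambda=p^{1/3}$.

By the theorem of Linnik and Skubenko (see [EO, §6]), there are $\gg p^2$ such matrices in $p^{1/3}\Omega_0$. So $\#(X_m(\mathbb Z)\cap\lambda Z)\ge c_2m$ for some $c_2>0$.

The compact set $Z$ has volume zero. It therefore has a regular neighbourhood $\Omega$ of volume less than $c_2/(2c_1)$. For this $\Omega$ and all large $p$, the number of points is at least twice the expected main term. ∎

By Theorem 2(b), the same sextic satisfies the asymptotic formula with a power saving along squarefree $m$.
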